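\documentclass{amsart}
\usepackage{amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Ex}[theorem]{Example}
\newtheorem*{question}{Question}
\newtheorem*{convention}{Convention}
\newtheorem*{background}{Backgrounds and Summary of Results}
\newtheorem*{tightflats}{Tight Flats}
\newtheorem*{organization}{Organization of the Paper}

\newcommand{\gate}{\mathfrak{g}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
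\newcommand{\cU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Lk}{\mathrm{Lk}}

\begin{document}
\title[Quasi-isometry invariance of maximal products]{Quasi-isometry invariance of maximal products in special cube complexes and hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry between hierarchically hyperbolic groups sends maximal product regions to maximal product regions, whatever their rank. In particular, maximal product subcomplexes of the universal covers of compact weakly special cube complexes are preserved in every dimension, and so is the intersection complex. This answers, for cube complexes, a question of Abbott, Genevois and Mart\'inez-Pedroza. As an application, we answer a question of Genevois by showing that containing $\F_2^n\times\Z^m$ is a quasi-isometry invariant among virtually compact special groups.
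\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{1}

\begin{background}
Many groups of non-positive curvature are assembled from subspaces which split as products, and their quasi-isometric classification usually begins with a proof that these subspaces are preserved. Kapovich and Leeb \cite{KaL97} proved this for the Seifert pieces of Haken manifolds, Bestvina, Kleiner and Sageev \cite{BKS08} for 2-dimensional right-angled Artin groups (RAAGs), and Fernandes \cite{Fer12} for graph 2-braid groups. For mapping class groups it is contained in the rigidity theorem of \cite{Ham05,BKMM12}. Oh \cite{Oh22} (see also \cite{Oh26}) proved it for the universal covers of all compact weakly special square complexes, and recorded the pattern of maximal products in a quasi-isometry invariant, the \textit{intersection complex}. This invariant has since been applied to graph 2-braid groups \cite{AO25,AO26} and to 2-dimensional right-angled Coxeter groups \cite{CDEK25}.

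The restriction to dimension two comes from the method, which rests on the structure of top-dimensional quasiflats \cite{Hua17}. Such quasiflats are now understood in great generality \cite{BHS21}. In higher dimensions, however, a maximal product may have smaller rank than the ambient space, and then it contains no top-dimensional flat. Maximal products are known to be preserved by quasi-isometries between RAAGs of any dimension \cite[Theorem 5.1]{AGM25}. Abbott, Genevois and Mart\'inez-Pedroza asked whether the same holds for all geometric special actions on median and quasi-median graphs \cite[Question 6.5]{AGM25}.

We prove such a theorem for all \textit{hierarchically hyperbolic groups} (HHGs). This class contains compact special groups and mapping class groups \cite{BHS17,BHS19}, fundamental groups of non-geometric graph manifolds \cite{HRSS22}, and extra-large type Artin groups \cite{HMS24}. An HHG comes with standard product regions $P_U$, each quasi-isometric to a product $F_U\times E_U$. Consider those for which both factors are unbounded. One of them is a \textit{maximal product region} if it is at finite Hausdorff distance from every other one which contains it in a bounded neighborhood. We identify maximal product regions which are at finite Hausdorff distance.

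\begin{thmx}\label{MainThm}
Let $G$ and $G'$ be HHGs. For all $\lambda\geq1$ and $\varepsilon\geq0$ there is a constant $D$ with the following property. If $\phi:G\to G'$ is a $(\lambda,\varepsilon)$-quasi-isometry and $P\subset G$ is a maximal product region, then there is a unique maximal product region $P'\subset G'$ such that the Hausdorff distance between $\phi(P)$ and $P'$ is at most $D$.
\end{thmx}

No condition is imposed on the two hierarchical structures. In particular, maximal product regions depend only on the group, and not on the structure used to define them.

A \textit{product subcomplex} of a CAT(0) cube complex is a convex subcomplex which is a product of two unbounded complexes. It is \textit{maximal} if it is maximal under inclusion and is at finite Hausdorff distance from every product subcomplex which contains it in a bounded neighborhood. The next theorem removes the dimension hypothesis from Oh's theorem and answers the question above for median graphs.

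\begin{thmx}\label{CubeThm}
Let $X$ and $X'$ be the universal covers of compact weakly special cube complexes or, more generally, CAT(0) cube complexes with factor systems and geometric group actions. Then every $(\lambda,\varepsilon)$-quasi-isometry $X\to X'$ sends each maximal product subcomplex to within Hausdorff distance $D=D(\lambda,\varepsilon,X,X')$ of a maximal product subcomplex.
\end{thmx}

We will see that a maximal product region is at finite Hausdorff distance from its stabilizer. Define the \textit{intersection complex} $I(G)$ as follows. Its vertices are the maximal product regions. Finitely many of them span a simplex if the intersection of their stabilizers, with the metric induced from $G$, contains a quasi-isometrically embedded plane. This intersection is the \textit{assigned group} of the simplex.

\begin{corx}\label{IntCor}
Let $G$ be an HHG.
\begin{enumerate}
\item A quasi-isometry from $G$ to an HHG $G'$ induces an isomorphism $I(G)\to I(G')$, and it sends each assigned group to within finite Hausdorff distance of the corresponding assigned group.
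\item A quasi-isometry from $G$ to an arbitrary finitely generated group sends each maximal product region to within finite Hausdorff distance of a subgroup.
\end{enumerate}
\end{corx}

Thus the intersection complex is available for graph braid groups on any number of strands, which are virtually compact special \cite{CW04}.

For special groups, Theorem \ref{CubeThm} can be applied again inside the factors of a maximal product. This leads to algebraic invariants. Genevois \cite{Gen26} proved that containing $\F_2\times\F_2$ is a quasi-isometry invariant among compact special groups, as was known for $\Z^2$ and $\F_2\times\Z$. He asked about all the groups $\F_2^n\times\Z^m$ \cite[Question 1.10]{Gen26}.

\begin{thmx}\label{SubgroupThm}
Let $G$ and $G'$ be quasi-isometric virtually compact special groups, and let $n,m\geq0$. Then $G$ contains $\F_2^n\times\Z^m$ if and only if $G'$ does.
\end{thmx}
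\end{background}

\begin{tightflats}
An asymptotic cone of an HHG is a median space. In place of top-dimensional flats we use \textit{tight flats}: convex products of $k$ lines in which no $k$-dimensional box has a direction orthogonal to it (Definition \ref{TightDef}). The limit of a maximal product region is a union of tight flats, and Theorem \ref{MainThm} is deduced from the following statement.

\begin{thmx}\label{FlatThm}
Every homeomorphism between asymptotic cones of HHGs sends tight flats to tight flats.
\end{thmx}

Local homology shows that the image of a tight flat is, near each point, a finite union of orthants. It is a flat exactly when there are always $2^k$ of them. The difficulty is that homeomorphisms do not preserve orthants. We show that they nevertheless preserve the \textit{number} of orthants (Proposition \ref{Count}).

\begin{Ex}
Let $T$ be an asymptotic cone of $\F_2$ and $\ell\subset T$ a line. The flat $\ell\times\ell\subset T\times T$ has four quadrants at each point, and branching separates each from the others. The flat $\ell\times\R\subset T\times\R$ also has four. But the homeomorphisms $(x,t)\mapsto(x,t+f(x))$ show that only its two half-planes have a topological meaning. We call these meaningful pieces \textit{sectors}. A quadrant in the first flat has two neighboring sectors, while a half-plane in the second has only one. This is how the topology detects that a half-plane must be counted twice.
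\end{Ex}

Several ingredients come from earlier work. The use of local homology in asymptotic cones goes back to \cite{KlL97,KaL97}, and the approximation by cube complexes in Lemma \ref{Cubulated} follows Bowditch \cite{Bow18}. The homological condition in Definition \ref{TightDef} is the one by which Huang, Kleiner and Stadler define Morse quasiflats. They observe in \cite{HKS23} that their results, combined with the argument of \cite{Hua17}, show that quasi-isometries between universal covers of compact special cube complexes preserve Morse flats. This is the closest precedent for Theorem \ref{FlatThm}, although we do not use it. Passing from flats to products by taking intersections is the strategy of \cite{BKS08,Oh22}. Step 2 of Proposition \ref{Complement} adapts an argument of Petyt and Spriano \cite{PS23}.

Our proof needs a chain condition on orthogonal complements. There are cocompact CAT(0) cube complexes without factor systems \cite{She25}, and we leave the following open.

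\begin{question}
Does Theorem \ref{FlatThm} hold for all CAT(0) cube complexes with geometric group actions?
\end{question}
\end{tightflats}

\begin{organization}
Section \ref{2} lists the known facts about HHGs and median spaces that we use. Section \ref{3} studies product regions, first in the group and then in its asymptotic cones. In Section \ref{4} we count orthants and prove Theorem \ref{FlatThm}. The remaining results are proved in Section \ref{5}.
\end{organization}

\section{Preliminaries}\label{2}

\subsection{Hierarchically Hyperbolic Groups}\label{2.1}
We refer to \cite{BHS19} and \cite[Section 2]{DHS20} for the full definition. An HHG is a finitely generated group $G$, with a word metric $d$, together with a set $\frS$ of \textit{domains}. For each $U\in\frS$ there are a hyperbolic space $\cC U$ and a coarsely Lipschitz map $\pi_U:G\to\cC U$ with quasiconvex image, all with uniform constants. Two distinct domains are nested ($\sqsubseteq$), orthogonal ($\perp$) or transverse. The group acts on $\frS$ with finitely many orbits, and all the data are equivariant.

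We write $d_U(x,y)$ for the distance between $\pi_U(x)$ and $\pi_U(y)$. A constant is \textit{uniform} if it depends only on $G$ and its structure. Two points \textit{agree} on a set of domains if $d_U(x,y)$ is uniformly bounded for $U$ in that set.

Since there are finitely many orbits, the sets $\pi_U(G)$ which are bounded are uniformly bounded. Such domains may be ignored in all the statements below. \textbf{From now on, $\frS$ consists only of the domains for which $\pi_U(G)$ is unbounded.}

Fix a large uniform constant $t_0$, and say that $U$ is \textit{relevant} for $x,y$ if $d_U(x,y)\geq t_0$. A \textit{frame} is a possibly empty set $\bW$ of pairwise orthogonal domains. We write $[\bW]$ for the set of domains nested in a member of $\bW$, and $[W]$ for $[\{W\}]$. For $\cA\subset\frS$, let $\cA^\perp$ be the set of domains orthogonal to all members of $\cA$. The following facts are in \cite{BHS19}.

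\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $V\sqsubseteq U$ and $U\perp W$, then $V\perp W$. Frames and $\sqsubseteq$-chains have at most $N$ elements, for a uniform $N$.
\item\label{H2} (Consistency and bounded geodesic image.) If $V$ is neither nested in nor orthogonal to $U$, there is a coarse point $\rho^U_V\in\cC V$. Whenever $U$ is relevant for $x,y$, this point is uniformly close to a geodesic from $\pi_V(x)$ to $\pi_V(y)$. If $U$ and $V$ are transverse, then for every $x$, either $\pi_U(x)$ is uniformly close to $\rho^V_U$ or $\pi_V(x)$ is uniformly close to $\rho^U_V$.
\item\label{H3} (Distance formula.) Let $\{r\}_t$ be $r$ if $r\geq t$ and $0$ otherwise. For $t\geq t_0$, the quantities $d(x,y)$ and $\sum_U\{d_U(x,y)\}_t$ are equal up to additive and multiplicative constants depending on $t$. In particular, only finitely many domains are relevant for a given pair.
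\item\label{H4} (Passing up.) For every $C$ there is $j$ such that, if $j$ domains are relevant for $x,y$, then one of them is properly nested in a domain $W$ with $d_W(x,y)>C$.
\item\label{H5} There is a coarse median $\mu$ of finite rank on $G$ such that $\pi_U\mu(x,y,z)$ is uniformly close to the center of the triangle $\pi_U(x),\pi_U(y),\pi_U(z)$.
\item\label{H6} Each frame $\bW=\{W_1,\dots,W_k\}$ has a \textit{product region} $P_\bW\subset G$, defined equivariantly. Its projection to each domain outside $[\bW]\cup\bW^\perp$ is uniformly bounded. For any $x_0,\dots,x_k\in G$, it contains a point which agrees with $x_0$ on $\bW^\perp$ and with $x_i$ on $[W_i]$ for each $i\geq1$.
\end{enumerate}

The last fact is \cite[Section 5.2]{BHS19} applied to $W_1,\dots,W_k$ in turn. It identifies $P_\bW$, up to uniform quasi-isometry, with a product $F_{W_1}\times\cdots\times F_{W_k}\times E_\bW$ on which $\mu$ is computed factor-wise. The domains of $F_{W_i}$ are $[W_i]$, and those of $E_\bW$ are $\bW^\perp$. A \textit{slice} $K$ is a subset obtained by fixing some, or none, of the factors. The \textit{domains of $K$} are those of the remaining factors. The \textit{gate} $\gate_K(x)$ is a point of $K$ which agrees with $x$ on the domains of $K$.

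\subsection{Asymptotic Cones and Median Spaces}\label{2.2}
Let $M$ be an asymptotic cone of $G$, taken with an ultrafilter $\omega$ and scaling factors $s_n\to\infty$. By results of Bowditch \cite{Bow16,Bow18}, the limit of $\mu$ is the median of a complete geodesic median metric of finite rank on $M$. This metric is bilipschitz equivalent both to the cone metric and to a CAT(0) metric. In particular, $M$ is contractible, and nearby maps into $M$ are homotopic through short paths.

We use the median metric, and convexity is always meant in the median sense. The \textit{interval} $[a,b]$ is the closed convex set $\{x\mid\mu(a,b,x)=x\}$. We need the following standard facts; see \cite{Bow24}.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} A non-empty closed convex set $K$ has a \textit{gate map} $\gate_K$. It is a 1-Lipschitz retraction, characterized by $\gate_K(x)\in[x,y]$ for all $y\in K$. Every point has arbitrarily small closed convex neighborhoods. A convex subset of a product is a product of convex subsets.
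\item\label{M2} A \textit{rectangle} is a cyclically ordered quadruple $(a,b,c,d)$, possibly with repetitions, in which each point lies in the interval between its neighbors. Its convex hull is the $\ell^1$-product $[a,b]\times[a,d]$. Opposite sides are called \textit{parallel}, and this is an equivalence relation on intervals. Two intervals are \textit{orthogonal} if they are parallel to adjacent sides of a rectangle. Orthogonality passes to subintervals. Pairwise orthogonal intervals with a common point span a convex product, and an interval orthogonal to each factor is orthogonal to the product.
\item\label{M3} For closed convex sets $A,K$, the sets $\gate_A(K)$ and $\gate_K(A)$ are closed and convex. The gate maps are mutually inverse isometries between them, and send intervals to parallel intervals.
\end{enumerate}

We say that $A$ is \textit{parallel into} $K$ if $\gate_K$ is injective on $A$. By \ref{M3}, this is equivalent to $\gate_A(K)=A$.

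\begin{convention}
When an asymptotic cone is fixed, statements about sequences are meant for $\omega$-almost every $n$, and we often omit the index $n$.
\end{convention}

Let $K$ be a non-empty limit of slices $K_n$. For $y\in K_n$, the points $\mu(x,y,\gate_{K_n}(x))$ and $\gate_{K_n}(x)$ agree on all domains. Hence $K$ is closed and convex, and $\gate_K$ is the limit of the maps $\gate_{K_n}$. A non-empty limit of product regions is the product of the limits of the factors.

\section{Product Regions}\label{3}

\subsection{Orthogonal Complements}\label{3.1}
The axioms of an HHG do not require product regions to have cobounded stabilizers. We show that the regions which matter to us have this property automatically.

\begin{lemma}\label{Chain}
Strictly increasing chains of sets of the form $[\bW]$, with $\bW$ a frame, have uniformly bounded length.
\end{lemma}
\begin{proof}
Let $l(W)\leq N$ be the greatest length of a $\sqsubseteq$-chain in $[W]$, and put $\nu(\bW)=\sum_{W\in\bW}(N+1)^{l(W)}$. Suppose $[\bW']\subsetneq[\bW]$. Then $\bW'$ is obtained by replacing one or more members of $\bW$, each by at most $N$ domains properly nested in it. Hence $\nu(\bW')<\nu(\bW)\leq N(N+1)^N$.
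\end{proof}

A domain $W$ is \textit{homogeneous} if there is a constant $c$ such that, for all $x,z\in G$, some $h\in\Stab(W)$ satisfies $d_V(hx,z)\leq c$ for all $V\in[W]$. As there are finitely many orbits of domains, $c$ can be taken uniform.

\begin{proposition}\label{Complement}
For every $\cA\subset\frS$, there is a frame $\bW$ of homogeneous domains such that $\cA^\perp=[\bW]$.
\end{proposition}
\begin{proof}
It is enough to treat a finite set $\cA=\{U_1,\dots,U_m\}$. Indeed, Lemma \ref{Chain} then shows that any set has the same orthogonal complement as one of its finite subsets. Put $\cU=\cA^\perp$ and $H=\bigcap_i\Stab(U_i)$, so that $H$ preserves $\cU$. Constants in this proof may depend on $\cA$.

\textbf{Step 1.} \textit{There is $c$ such that, for each $z\in G$, some $h\in H$ satisfies $d_V(h,z)\leq c$ for $V\in\cU$ and $d_V(h,1)\leq c$ for $V\notin\cU$.}

For each $i$, choose two slices $E_i,E_i'$ of $P_{\{U_i\}}$ with domains $U_i^\perp$ whose projections to $\cC U_i$ are at distance at least $t_0$. Let $r=\gate_{E_1}\circ\cdots\circ\gate_{E_m}$. Up to an error independent of $z$, the point $r(z)$ has the same projection as $z$ to each domain in $\cU$, and the same projection as $1$ to every other domain. By \ref{H3}, $r(z)$ is within a distance $R$, independent of $z$, of all the $E_i$ and $E_i'$.

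Hence each $r(z)^{-1}U_i$ is relevant for some pair of points in the $R$-ball about $1$. There are only finitely many such domains, so $r(z)^{-1}(U_1,\dots,U_m)$ takes finitely many values. Therefore $r(G)$ lies in finitely many cosets $Hg$, and so in a bounded neighborhood of $H$. Take $h\in H$ close to $r(z)$.

\textbf{Step 2.} \textit{The $\sqsubseteq$-maximal elements of $\cU$ are pairwise orthogonal.}

Otherwise two of them, $U$ and $V$, are transverse. We claim that for all $j$ and $T$ there is $z\in G$ such that at least $j$ maximal elements $Y$ of $\cU$ satisfy $d_Y(1,z)\geq T$. This is clear for $j=0$.

Given the claim for $j$, choose $z$ for a threshold much larger than $T$, and choose $h$ by Step 1. By equivariance, the distances from $\pi_{hU}(h)$ to $\rho^{hV}_{hU}$ and from $\pi_{hV}(h)$ to $\rho^{hU}_{hV}$ do not depend on $h$. So by \ref{H2}, one of $d_{hU}(1,h)$ and $d_{hV}(1,h)$, say the first, is bounded independently of $h$. Thus $hU$ is not one of the $j$ given domains.

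Choose $z'\in P_{\{hU\}}$ which agrees with $h$ on $(hU)^\perp$ and has $d_{hU}(1,z')\geq T$. Since $d(h,P_{\{hU\}})=d(1,P_{\{U\}})$, the number $d_Y(z',h)$ is bounded independently of $h$ for every $Y$ not nested in $hU$. This applies to the $j$ given domains, because they are maximal. So $z'$ proves the claim for $j+1$.

By Step 1, we may also arrange in the claim that $d_Y(1,z)\leq c$ for all $Y\notin\cU$. For large $j$, \ref{H4} then shows that a maximal element of $\cU$ is properly nested in another element of $\cU$, a contradiction.

Since $\cU$ is closed under nesting, $\cU=[\bW]$ for the frame $\bW$ of its maximal elements. A finite index subgroup of $H$ fixes each member of $\bW$, so these are homogeneous by Step 1.
\end{proof}

\begin{definition}
A frame $\bW$ with at least two members is \textit{maximal} if $[\bW]$ is maximal under inclusion among such frames. In this case $P_\bW$ is a \textit{maximal product region}.
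\end{definition}

\begin{lemma}\label{Maximal}
The following hold.
\begin{enumerate}
\item If $\cA,\cB\subset\frS$ are non-empty and $\cB\subset\cA^\perp$, then $\cA\cup\cB\subset[\bW]$ for some maximal frame $\bW$.
\item If $\bW$ is maximal, then its members are homogeneous, $\bW^\perp=\emptyset$, and $[\bW]=[W]\cup W^\perp$ for each $W\in\bW$.
\item No maximal product region lies in a bounded neighborhood of another.
\item Each ball meets only finitely many maximal product regions. Consequently they fall into finitely many orbits, and each is at finite Hausdorff distance from its stabilizer.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Proposition \ref{Complement} to $\cA$ and to $\cA^\perp$, and let $\bW'$ be the union of the two frames obtained. It is a frame of at least two homogeneous domains, and $\cA\cup\cB\subset[\bW']$. Now use Lemma \ref{Chain}.

(2) Take $\cA=[W]$ and $\cB=W^\perp$ above. Then $[\bW]\subset[W]\cup W^\perp\subset[\bW']$, so $\bW=\bW'$ by maximality. Finally $\bW^\perp\subset W^\perp\subset[\bW]$ forces $\bW^\perp=\emptyset$.

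(3) By (2), $[\bW]$ is exactly the set of domains on which $P_\bW$ has unbounded projection.

(4) Let $x\in P_\bW$ and $W\in\bW$. There are points $x_0,y_0$ at uniformly bounded distance with $d_W(x_0,y_0)$ much larger than $t_0$. By homogeneity we may assume that $x_0$ agrees with $x$ on $[W]$. Let $y$ be the gate of $y_0$ on the slice $F_W$ through $x$. Then $d(x,y)$ is uniformly bounded and $W$ is relevant for $x,y$. So $x$ determines $W$ up to finitely many choices. For the last assertion, note that $x^{-1}\bW$ takes only finitely many values as $x$ ranges over $P_\bW$.
\end{proof}

\begin{remark}\label{SameDef}
This definition agrees with that of Section \ref{1}. Let $U$ be any domain of the original structure such that $F_U$ and $E_U$ are unbounded. By (1) and \ref{H3}, $P_U$ lies in a bounded neighborhood of some $P_\bW$ with $\bW$ maximal. By (2), $P_\bW$ is at finite Hausdorff distance from $P_W$ for each $W\in\bW$. The distances involved are uniform, since there are finitely many orbits.
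\end{remark}

The next lemma ensures that the regions we construct do not disappear in asymptotic cones.

\begin{lemma}\label{Near}
Let $\Xi\subset G$ be finite, and let $\cA$ be a set of domains each of which is relevant for some pair of points of $\Xi$. Let $\bW$ be a frame with $\cA\cup\cA^\perp\subset[\bW]\cup\bW^\perp$. Then, for $x\in\Xi$,
$$d(x,P_\bW)\leq C\sum_{y\in\Xi}(d(x,y)+1),$$
where $C$ is uniform.
\end{lemma}
\begin{proof}
The gate $x'$ of $x$ on $P_\bW$ agrees with $x$ on $[\bW]\cup\bW^\perp$. Let $Y$ be any other domain. Some $U\in\cA$ is not orthogonal to $Y$. Also $Y$ is not nested in $U$, since $[\bW]\cup\bW^\perp$ is closed under nesting.

The domain $U$ is relevant for a pair of points of $P_\bW$ and for a pair of points of $\Xi$. By \ref{H2}, $\rho^U_Y$ is uniformly close both to $\pi_Y(x')$ and to a geodesic between two points of $\pi_Y(\Xi)$. Hence $d_Y(x,x')\leq\max_{y\in\Xi}d_Y(x,y)$ up to a uniform error, and \ref{H3} applies.
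\end{proof}

\subsection{Product Regions in Asymptotic Cones}\label{3.2}
Let $a,b\in M$ be represented by $(a_n)$ and $(b_n)$. A sequence $\cA=(\cA_n)$ of sets of domains \textit{supports} the interval $[a,b]$ if
$$\lim_\omega\frac1{s_n}\sum_{U\notin\cA_n}\{d_U(a_n,b_n)\}_t=0$$
for some $t\geq t_0$, and hence for all larger $t$. By \ref{H3} and the inequality $\{r+r'\}_{2t}\leq2\{r\}_t+2\{r'\}_t$, this does not depend on the representatives.

\begin{lemma}\label{Support}
Supports have the following properties.
\begin{enumerate}
\item The domains relevant for $a_n,b_n$ support $[a,b]$. The empty set supports $[a,b]$ only if $a=b$. The intersection of two supports is a support. A common support of $[a,b]$ and $[b,c]$ supports $[a,c]$.
\item A support of an interval supports its subintervals and its parallel copies.
\item Let $K$ be a non-empty limit of slices. An interval supported by the domains of these slices is parallel into $K$.
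\item Two orthogonal intervals have supports $\cA$ and $\cB$ with $\cB\subset\cA^\perp$.
\item Let $\mathcal T$ be a non-empty family of intervals closed under finite intersections. Then some $\tau\in\mathcal T$ has a support $\cA$, consisting of domains relevant for its endpoints, such that $\cA^\perp$ supports every interval orthogonal to some member of $\mathcal T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from the definition, \ref{H3} and the inequality above.

(2) The endpoints of a subinterval of $[a,b]$ have the form $\mu(a,b,u)$, $\mu(a,b,v)$. Those of a parallel copy have the form $\mu(u,v,a)$, $\mu(u,v,b)$. Use the same formulas to define representatives. By \ref{H5}, their distance in each $\cC U$ is at most $d_U(a_n,b_n)$ plus a uniform constant.

(3) Suppose that two points $u,v$ of the interval have the same gate. Gates preserve the projections to the domains of the slices, so $[u,v]$ is supported by the complement of this set of domains. By (2), it is also supported by the set itself. Hence $u=v$ by (1).

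(4) By (2), it suffices to consider the sides $[a,b]$ and $[a,d]$ of a rectangle $(a,b,c,d)$. Its corners are also represented by
$$a'=\mu(a_n,b_n,d_n),\quad b'=\mu(a_n,b_n,c_n),\quad c'=\mu(d_n,c_n,b'),\quad d'=\mu(d_n,c_n,a').$$
In a tree these formulas give either $a'=b'$ and $d'=c'$, or $a'=d'$ and $b'=c'$. The same alternative therefore holds in each $\cC U$, up to a uniform error.

For a large uniform $t$, put $\cA_n=\{U\mid d_U(a',b')\geq t\}$ and $\cB_n=\{V\mid d_V(a',d')\geq t\}$. These are disjoint supports of the two sides. Let $U\in\cA_n$ and $V\in\cB_n$. Then $U$ is relevant both for $a',b'$ and for $d',c'$. If $V$ were neither nested in nor orthogonal to $U$, then by \ref{H2}, $\rho^U_V$ would be uniformly close to both $\pi_V(a')$ and $\pi_V(d')$. This is impossible for large $t$. Symmetrically, $U$ is nested in or orthogonal to $V$. As $U\neq V$, they are orthogonal.

(5) By Proposition \ref{Complement} and Lemma \ref{Chain}, we can choose $\tau\in\mathcal T$ and a support $\cA$ of $\tau$ such that $\cA^\perp$ is maximal under inclusion. Intersecting $\cA$ with the relevant domains does not change $\cA^\perp$, by maximality. Suppose that $B$ is orthogonal to $\tau'\in\mathcal T$, and take supports $\cA'$ of $\tau'$ and $\cB$ of $B$ as in (4). Then $\cA\cap\cA'$ supports $\tau\cap\tau'$, so $\cB\subset(\cA\cap\cA')^\perp=\cA^\perp$.
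\end{proof}

\textbf{From now on, an arc is an interval homeomorphic to $[0,1]$, and a line is a convex subset isometric to $\R$.}

\begin{lemma}\label{Generic}
Let $K$ be a limit of slices $F_{W_n}$ with $W_n$ homogeneous, and let $p\in K$. Then $K$ contains a union $\Sigma$ of two or three rays from $p$, pairwise meeting only in $p$, such that:
\begin{enumerate}
\item the union of any two of the rays is a line;
\item an interval orthogonal to an arc in $\Sigma$ is supported by $W_n^\perp$;
\item if there are only two rays, then $\Sigma=K$.
\end{enumerate}
\end{lemma}
We call $\Sigma$ a \textit{generic star} at $p$, and the lines in (1) \textit{generic lines}.
\begin{proof}
As there are finitely many orbits, it suffices to work with one homogeneous domain $W$ and with constants depending only on $W$. The group $\Stab(W)$ acts coboundedly on the unbounded quasiconvex set $\pi_W(G)$. So it contains an element $g$ which is loxodromic on $\cC W$ \cite[Proposition 3.2]{CCMT15}.

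For any such $g$, the diameter of $\pi_V(\langle g\rangle)$ is bounded independently of the domain $V$ properly nested in $W$. Indeed, the quasi-geodesic $\pi_W(g^j)$ is near $\rho^V_W$ only for $j$ in a range of bounded length. By \ref{H2}, $\pi_V(g^j)$ is coarsely constant before that range and after it.

Put $g_1=g$ and $g_2=g^{-1}$. If $\Stab(W)$ does not preserve the pair of fixed points of $g$ at infinity, let $g_3$ be a conjugate of $g^{\pm1}$ whose attracting point is not in this pair. Let $S$ be the set of non-negative powers of the $g_i$.

Given a point $x$ in a slice $F_W$, choose $h\in\Stab(W)$ which agrees with $x$ on $[W]$, and let $S_x$ be the gate of $hS$ on the slice. The points of $S_x$ agree with $x$ on all domains other than $W$. Their projections to $\cC W$ form two or three uniform quasi-geodesic rays with uniformly bounded overlaps. By \ref{H3}, $\pi_W$ is a uniform quasi-isometric embedding on $S_x$. By \ref{H5}, if $a,b$ lie on the union of two rays, then $\mu(a,b,z)$ is uniformly close to that union for every $z$.

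Let $\Sigma$ be the limit of the sets $S_{x_n}$, where $(x_n)$ represents $p$. It satisfies (1), and its arcs are supported by $\{W_n\}$. By Lemma \ref{Support}(1), every support of such an arc contains $W_n$. So (2) follows from Lemma \ref{Support}(4).

Finally, suppose that $\Stab(W)$ preserves the pair of fixed points. Any point $z$ of the slice agrees on $[W]$ with some $h'\in\Stab(W)$. The quasi-geodesics $\pi_W(h\langle g\rangle)$ and $\pi_W(h'\langle g\rangle)$ have the same endpoints, so they are uniformly close. Given $V$ properly nested in $W$, choose points of $h\langle g\rangle$ and $h'\langle g\rangle$ whose projections to $\cC W$ are close to each other and far from $\rho^V_W$. By \ref{H2}, $V$ is not relevant for them. Hence $z$ agrees with $x$ on all domains other than $W$, and $z$ is uniformly close to $S_x$. This proves (3).
\end{proof}

\section{Tight Flats}\label{4}
Throughout this section, $M$ and $M'$ are asymptotic cones of HHGs, $k\geq1$ is fixed, and homology is singular homology with coefficients in $\Z/2$.

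\subsection{Tight Boxes and Essential Discs}\label{4.1}

\begin{definition}\label{TightDef}
A \textit{$k$-box} is a convex subset which is a product $I_1\times\cdots\times I_k$ of arcs. It is \textit{tight} if no non-degenerate interval is orthogonal to a subarc of each $I_j$. A \textit{tight flat} is a convex product of $k$ lines all of whose $k$-boxes are tight. An \textit{essential disc} is a subset $Z\subset M$ homeomorphic to $\R^k$ such that $H_k(Z,Z-z)\to H_k(M,M-z)$ is injective for all $z\in Z$.
\end{definition}

Homeomorphisms clearly preserve essential discs.

\begin{lemma}\label{Basic}
Tight boxes have the following properties.
\begin{enumerate}
\item A tight box has no parallel copy other than itself. A tight flat which is parallel into a closed convex set $K$, or lies in a bounded neighborhood of $K$, is contained in $K$.
\item If $I\times\tau$ and $J\times\tau$ are tight boxes, and the arcs $I,J$ meet only in a common endpoint $p$, then $(I\cup J)\times\tau$ is a tight box.
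\end{enumerate}
\end{lemma}
\begin{proof}
(1) A box and a distinct parallel copy span the product of the box with a non-degenerate interval, which contradicts tightness. By \ref{M3}, a tight flat $Z$ which is parallel into $K$ therefore lies in $K$. If $Z$ lies in a bounded neighborhood of $K$, then $\gate_Z(K)$ is a coarsely dense convex subset of a product of lines. So it is all of $Z$, and $Z$ is parallel into $K$.

(2) Write $I=[p,a]$ and $J=[p,b]$. Then $\mu(p,a,b)\in I\cap J$, so $p\in[a,b]$. A point $y\in[a,b]$ outside $I\cup J$ would give a non-degenerate rectangle $(p,\mu(p,a,y),y,\mu(p,b,y))$. A subarc of $J$ would then be orthogonal to $\tau$ and to a subarc of $I$, contradicting tightness. So $I\cup J=[a,b]$ is an arc. It is orthogonal to $\tau$, and each of its subarcs contains a subarc of $I$ or of $J$.
\end{proof}

\begin{lemma}\label{Essential}
The interior of a tight $k$-box $C$ is an essential disc.
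\end{lemma}
\begin{proof}
Let $r=\gate_C$. Each point outside $C$ has a closed convex neighborhood $\Omega$ disjoint from $C$. By \ref{M3} and Lemma \ref{Basic}(1), the convex set $r(\Omega)$ contains no $k$-box. So it lies in a coordinate hyperplane of $C$.

Let $c$ be a fundamental chain of $C$, and suppose that it vanishes in $H_k(M,M-z)$ for an interior point $z$. Write $c=\partial b+c'$, where $c'$ is a chain in $M-z$. The compact support of $c'$ is covered by finitely many sets, each of which is mapped by $r$ either into a coordinate hyperplane or off a neighborhood of $z$. So $r_*c'$ misses some interior point $z'$ of $C$. Then $c=\partial r_*b+r_*c'$ vanishes in $H_k(C,C-z')$, which is absurd.
\end{proof}

\begin{lemma}\label{Cubulated}
Each point $p$ of an essential disc $Z$ has a neighborhood in $Z$ which is a finite union of tight $k$-boxes with a corner at $p$.
\end{lemma}
\begin{proof}
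We use the following construction from \cite[Section 3]{Bow18}. A finite subset of $M$ generates a finite median subalgebra, which is the vertex set of a finite CAT(0) cube complex $\Delta$. Choosing a geodesic for each parallelism class of edges, and taking products, extends its inclusion to an embedding $\Delta\subset M$. Each cube is then a product of geodesics in pairwise orthogonal intervals.

\textbf{Step 1.} \textit{Near $p$, the set $Z$ lies in the $k$-skeleton of such a complex.}

Let $Z_0\subset Z$ be a closed ball with $p$ in its interior. Let $\Omega$ be a small ball in $M$ about $p$, at positive distance from $\partial Z_0$, with $Z\cap\Omega\subset Z_0$. Triangulate $Z_0$ finely, with $p$ as a vertex, and construct $\Delta$ from the vertices.

Convex subcomplexes of $\Delta$ are contractible. So there is a map $f:Z_0\to\Delta^{(k)}$ which fixes the vertices and sends each simplex into the smallest convex subcomplex containing its vertices. By \ref{M1}, $f$ is as close to the inclusion as we wish, if the triangulation is fine enough. The two maps are then joined by a homotopy which keeps $\partial Z_0$ out of $\Omega$. For $z\in Z\cap\Omega$, the map $f$ thus represents a non-zero class in $H_k(M,M-z)$. Hence $z\in f(Z_0)\subset\Delta^{(k)}$.

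\textbf{Step 2.} \textit{Near $p$, the set $Z$ is a union of $k$-cubes.}

Subdivide $\Delta$ so that the cubes containing $p$ lie in $\Omega$. Let $\sigma$ be a $k$-cube containing $p$. Its interior $\sigma^\circ$ is open in $\Delta^{(k)}$, so $Z\cap\sigma^\circ$ is open in $Z$. By invariance of domain it is open in $\sigma^\circ$. It equals $Z_0\cap\sigma^\circ$, so it is also closed in $\sigma^\circ$. Thus either $\sigma\subset Z$ or $\sigma^\circ$ misses $Z$. Since $Z\cap\Delta^{(k-1)}$ is nowhere dense in $Z$, the cubes of the first kind cover a neighborhood of $p$ in $Z$.

\textbf{Step 3.} \textit{These cubes are tight boxes.}

Let $\sigma=\gamma_1\times\cdots\times\gamma_k\subset Z$, where $\gamma_j$ is a geodesic from $p$ to $a_j$. It represents a non-zero class in $H_k(M,M-z)$ for each $z\in\sigma^\circ$.

Suppose that there is a point $y\in[p,a_1]$ outside $\gamma_1$. A geodesic $\gamma'$ from $p$ to $a_1$ through $y$ misses the point $y'\in\gamma_1$ which is as far from $p$ as $y$ is. The interval $[p,a_1]$ is a retract of $M$, so $\gamma_1$ and $\gamma'$ are homotopic in it relative to their endpoints. Multiplying this homotopy by $\gamma_2\times\cdots\times\gamma_k$ shows that the class of $\sigma$ vanishes at the interior points with first coordinate $y'$. This contradiction, and the same argument for the other sides, shows that $\sigma$ is a box.

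If $\sigma$ is not tight, then by \ref{M2} some $k$-box $\sigma'\subset\sigma$ has a distinct parallel copy. So $\sigma'$ is a face of an embedded $(k+1)$-cube, and it is homologous to the union of the other faces. These miss the center of $\sigma'$, again a contradiction.
\end{proof}

\subsection{Counting Orthants}\label{4.2}
The group enters through the next lemma, which describes how a tight box can be continued across a face.

\begin{lemma}\label{Continuation}
Let $I\times\tau$ be a tight box, where the arc $I$ meets the face $\tau$ in its endpoint $p$. After replacing $\tau$ by a smaller box neighborhood of $p$ in $\tau$, there are a closed convex set $K$ and a generic star $\Sigma\subset K$ at $p$ such that:
\begin{enumerate}
\item $K$ contains every interval $[p,z]$ which is orthogonal to a box neighborhood of $p$ in $\tau$; in particular, $I\subset K$;
\item an interval orthogonal to an arc in $\Sigma$ is orthogonal to every interval in $K$;
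\item $J\times\tau$ is a tight box for every arc $J\subset\Sigma$ starting at $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{Support}(5) to the box neighborhoods of $p$ in $\tau$. After shrinking $\tau$, we obtain a support $\cA$ of $\tau$ such that $\cA^\perp$ supports every interval orthogonal to such a neighborhood. Write $\cA^\perp=[\bW]$ as in Proposition \ref{Complement}. By Lemma \ref{Near}, the limit $P$ of the regions $P_{\bW_n}$ is non-empty. Put $q=\gate_P(p)$ and write $P=K\times E$, where $K$ and $E$ pass through $q$ and are limits of slices with domains $[\bW]$ and $\bW^\perp$.

Since $\cA\subset\bW^\perp$, the box $\tau$ is parallel into $E$ by Lemma \ref{Support}(3). As $\gate_E(p)=q$, the interval $[p,q]$ is orthogonal to $\tau$. It is therefore supported by $[\bW]$, and so parallel into $K$. But $\gate_K(p)=q$. Hence $p=q$ and $\tau\subset E$. An interval $[p,z]$ as in (1) is also parallel into $K$. It contains $\gate_K(z)$, so $z=\gate_K(z)$. This proves (1).

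The set $K$ is a product of non-degenerate factors, one for each member of $\bW$, and the arc $I$ lies in one of them. A second factor would contain a non-degenerate interval orthogonal to both $I$ and $\tau$. So $\bW$ consists of a single homogeneous domain, and Lemma \ref{Generic} provides $\Sigma$. An interval orthogonal to an arc in $\Sigma$ is supported by $\bW^\perp$, hence parallel into $E$. This proves (2).

Finally, $J\times\tau$ is a box in $K\times E$. By (2), an interval violating its tightness would violate the tightness of $I\times\tau$.
\end{proof}

Fix $p\in M$. Two arcs starting at $p$ either share an initial subarc or meet only in $p$. Let $\Lk(p)$ be the flag complex whose vertices are the germs of such arcs, two germs being adjacent if they have orthogonal representatives. We write $\Lk(I)$ for the set of neighbors of a vertex $I$. A simplex determines the germ of a box with a corner at $p$. By \ref{M1}, two such germs meet in the face spanned by their common vertices.

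An \textit{orthant} is a simplex with $k$ vertices which is represented by a tight box. It is a maximal simplex of $\Lk(p)$. By Lemma \ref{Cubulated}, the germ at $p$ of an essential disc $Z$ is the union of a finite set $\cO(Z,p)$ of orthants. As $Z$ is a manifold, each codimension-1 face of a member of $\cO(Z,p)$ lies in exactly two members.

Let $\sigma=\{I_1,\dots,I_k\}$ be an orthant, and let $\tau_j$ be its face opposite to $I_j$. We say that $I_j$ is \textit{free} in $\sigma$ if exactly one vertex $I_j^*$ other than $I_j$ is adjacent to all the vertices of $\tau_j$. In Lemma \ref{Continuation} for $I_j\times\tau_j$, this is exactly the case where $\Sigma=K$ is a line. In that case, $I_j$ and $I_j^*$ have the same neighbors, and $\tau_j\cup\{I_j^*\}$ is an orthant. Hence the transposition of $I_j$ and $I_j^*$ is an automorphism of $\Lk(p)$. It follows that the new orthant has the same free indices, with the same pairs $\{I_i,I_i^*\}$.

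\begin{definition}
If $\sigma$ has $e$ free vertices, the \textit{sector} $\fra(\sigma)$ is the set of $2^e$ orthants obtained by replacing some of the free vertices $I_j$ by $I_j^*$. We also regard $\fra(\sigma)$ as the germ of their union.
\end{definition}

By the preceding paragraph, the sectors partition the orthants at $p$. An essential disc through $p$ which contains $\sigma$ contains a second orthant along each $\tau_j$. Therefore it contains all of $\fra(\sigma)$.

\begin{lemma}\label{Extension}
Every orthant $\sigma=\{I_1,\dots,I_k\}$ lies in a tight box $\prod_j(I_j\cup J_j)$ with $p$ in its interior, such that $\Lk(J_j)\subset\Lk(I_j)$ for all $j$. If $I_1$ is not free, then $J_1$ can be chosen different from any one prescribed vertex.
\end{lemma}
\begin{proof}
For $j=1,\dots,k$ in turn, apply Lemma \ref{Continuation} to $I_j$ and $\tau=\prod_{i<j}(I_i\cup J_i)\times\prod_{i>j}I_i$. Let $J_j$ be an initial arc of a ray of $\Sigma$ whose germ is not $I_j$, and use Lemma \ref{Basic}(2). The inclusion of links follows from Lemma \ref{Continuation}(2). If $I_1$ is not free, then $\Sigma$ has three rays at the first step, so there are at least two choices for $J_1$.
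\end{proof}

\begin{proposition}\label{Count}
Let $\Phi:M\to M'$ be a homeomorphism, $Z\subset M$ an essential disc and $p\in Z$. Then $|\cO(\Phi(Z),\Phi(p))|=|\cO(Z,p)|$.
\end{proposition}
\begin{proof}
It suffices to describe topologically the sectors in $Z$ and the number of orthants in each.

\textbf{Step 1.} \textit{If $\sigma'\notin\fra(\sigma)$, then some essential disc through $p$ contains $\sigma$ but not $\sigma'$.}

Take a box $\prod_j(I_j\cup J_j)$ from Lemma \ref{Extension}. Its interior is an essential disc, and $J_j=I_j^*$ whenever $I_j$ is free. We are done unless it contains $\sigma'$. In that case $\sigma'$ contains $J_j$ for some non-free index, say $j=1$. Apply Lemma \ref{Extension} again, this time with a vertex $J_1'\neq J_1$. The vertices of the new box are $I_1$, $J_1'$ and neighbors of $I_1$. Since $J_1$ is none of these, the new box does not contain $\sigma'$.

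Now let $Z_1,\dots,Z_m$ be essential discs through $p$. Take the interior in $Z$ of $Z\cap Z_1\cap\cdots\cap Z_m$. The germ at $p$ of its closure is the union of the orthants common to all these discs, so it is a union of sectors. By what we just proved, the sectors in $Z$ are exactly the minimal non-empty germs of this form. Hence $\Phi$ sends sectors to sectors.

\textbf{Step 2.} Call two distinct sectors \textit{adjacent} if their intersection has dimension $k-1$, that is, if they contain orthants with a common codimension-1 face. Let $\deg\fra$ be the minimum, over all essential discs through $p$ containing $\fra$, of the number of sectors in the disc which are adjacent to $\fra$. By Step 1, this is a topological invariant. \textit{We claim that $\deg\fra(\sigma)=k-e$, where $e$ is the number of free vertices of $\sigma$.}

Consider any essential disc through $p$ containing $\sigma$. For each non-free index $j$, let $\sigma_j$ be its second orthant along $\tau_j$. Then $\fra(\sigma_j)$ is adjacent to $\fra(\sigma)$. Suppose that $\sigma_i$ and $\sigma_j$ lie in one sector $\mathfrak b$, with $i\neq j$. Then every vertex of $\sigma$ is a vertex of $\mathfrak b$. But $\mathfrak b$ is a join of $k$ sets, each a single vertex or a non-adjacent pair. So $\sigma\in\mathfrak b$, which contradicts $\sigma_j\notin\fra(\sigma)$. Hence $\deg\fra(\sigma)\geq k-e$.

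For the reverse inequality, use the box of Lemma \ref{Extension}. Consider an orthant of this box which is not in $\fra(\sigma)$ but shares a codimension-1 face with a member of $\fra(\sigma)$. It contains $J_j$ for exactly one non-free index $j$. Since $\Lk(J_j)\subset\Lk(I_j)$, each vertex $I_i$ which is free in $\sigma$ is also free in $\tau_j\cup\{J_j\}$, with the same $I_i^*$. So the orthant belongs to $\fra(\tau_j\cup\{J_j\})$. There are thus at most $k-e$ adjacent sectors in the box, and the claim follows.

We conclude that
$$|\cO(Z,p)|=\sum_{\fra\subset Z}2^{\,k-\deg\fra},$$
and the right-hand side is preserved by $\Phi$.
\end{proof}

The following is a version of a well-known bound for cycles in flag complexes (\textit{cf}.\ \cite{Mes03}).

\begin{lemma}\label{Octahedron}
Let $\cO$ be a non-empty finite set of maximal simplices of a flag complex, each with $k$ vertices. Suppose that each codimension-1 face of a member lies in exactly two members. Then $|\cO|\geq2^k$. If equality holds, then $\cO$ is the set of top simplices of a join of $k$ non-adjacent pairs.
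\end{lemma}
\begin{proof}
For $k=1$, the hypothesis on the empty face says that $|\cO|=2$. For $k>1$, take two members $\tau\cup\{I\}$ and $\tau\cup\{J\}$. By maximality, $I$ and $J$ are not adjacent. The set $\cO_I$ of faces opposite to $I$ in members of $\cO$ satisfies the hypothesis in the link of $I$, and likewise for $\cO_J$. By induction, $|\cO|\geq|\cO_I|+|\cO_J|\geq2^k$.

If equality holds, then every member contains $I$ or $J$. So the second member containing a face $\tau'\in\cO_I$ is $\tau'\cup\{J\}$. Thus $\cO_I=\cO_J$, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FlatThm}]
Let $Z\subset M'$ be the image of a $k$-dimensional tight flat. It is closed, and it is an essential disc by Lemma \ref{Essential}. By Proposition \ref{Count}, it has $2^k$ orthants at every point. By Lemmas \ref{Octahedron} and \ref{Basic}(2), every point of $Z$ has a neighborhood in $Z$ which is a tight box.

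Two such boxes with overlapping interiors meet in a box. So their coordinates differ by translations, permutations and changes of sign. This gives $Z$ a Euclidean structure, which is complete because $Z$ is closed in $M'$. As $Z$ is simply connected, the developing map identifies it with $\R^k$, in such a way that small coordinate boxes are tight boxes. By Lemma \ref{Basic}(2), all coordinate boxes are then tight boxes. Hence $Z$ is a tight flat.
\end{proof}

\section{Quasi-isometry Invariants}\label{5}

\subsection{Maximal Product Regions}\label{5.1}
Let $P\subset M$ be a non-empty limit of maximal product regions $P_{\bW_n}$. By Lemma \ref{Maximal}(2), it is a product of $k\geq2$ factors to which Lemma \ref{Generic} applies. Write
$$P=K_1\times\cdots\times K_r\times\R^e,\qquad r+e=k,$$
where $K_1,\dots,K_r$ are the factors which are not lines. A \textit{generic flat} is a subset $L_1\times\cdots\times L_r\times\R^e$, where $L_i$ is a generic line in $K_i$. Every point of $P$ lies in a generic flat.

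Generic flats are tight. Indeed, an interval orthogonal to an arc in each of the $k$ lines is supported by $\bW^\perp=\emptyset$, by Lemma \ref{Generic}(2).

\begin{proposition}\label{ConeProduct}
Let $\Phi:M\to M'$ be a bilipschitz homeomorphism. Then $\Phi(P)$ is contained in a limit of maximal product regions.
\end{proposition}
\begin{proof}
By Theorem \ref{FlatThm}, $\Phi(F)$ is a tight flat for each generic flat $F$.

\textbf{Step 1.} \textit{The coordinate lines of the flats $\Phi(F)$ can be divided into two non-empty families $\mathcal L_1,\mathcal L_2$, such that every arc in a line of $\mathcal L_1$ is orthogonal to every arc in a line of $\mathcal L_2$.}

If $r=0$, there is only one generic flat and this is clear. Suppose $r\geq1$. For $x\in F=L_1\times\cdots\times L_r\times\R^e$, let $F^0_x$ be the copy of $\R^e$ through $x$, and $F^i_x$ the copy of $L_i\times\R^e$ through $x$. Each point of $K_j$ is the intersection of three generic lines. So each of the sets $F^0_x,\dots,F^r_x$ is an intersection of generic flats.

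Their images are therefore closed convex subsets of $\Phi(F)$. Being homeomorphic to Euclidean spaces, they are coordinate subflats. Thus the $k$ coordinate directions of $\Phi(F)$ consist of the $e$ directions of $\Phi(F^0_x)$ and, for each $i\geq1$, one further direction $\ell_i(F)$ of $\Phi(F^i_x)$.

Two convex products of lines at finite Hausdorff distance are parallel into each other, as in Lemma \ref{Basic}(1). The gate map between them sends coordinate lines to parallel coordinate lines. All the sets $\Phi(F^0_x)$ are at finite Hausdorff distance from each other, and so are all the sets $\Phi(F^i_x)$ with a given $L_i$. Hence, up to parallelism, the first $e$ directions do not depend on $F$, and $\ell_i(F)$ depends only on $L_i$.

Let $\mathcal L_1$ consist of the lines in the directions $\ell_1(F)$, and $\mathcal L_2$ of the other coordinate lines. Given two generic flats $F$ and $\widetilde F$, form the generic flat with the first line of $F$ and the other lines of $\widetilde F$. Its image shows that $\ell_1(F)$ is orthogonal to every direction of $\Phi(\widetilde F)$ other than $\ell_1(\widetilde F)$.

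\textbf{Step 2.} For each arc $A$ in a line of $\mathcal L_1$, let $\cA(A)$ be the support given by Lemma \ref{Support}(5) for $\mathcal T=\{A\}$. By Proposition \ref{Complement} and Lemma \ref{Chain}, there is a union $\cA$ of finitely many of these supports such that $\cU=\cA^\perp$ is minimal. Then $\cU$ supports all arcs in lines of $\mathcal L_2$. By minimality $\cU\subset\cA(A)^\perp$ for every $A$, so $\cU^\perp$ supports all arcs in lines of $\mathcal L_1$. In particular, $\cU$ and $\cU^\perp$ are non-empty.

By Lemma \ref{Maximal}(1), there are maximal frames $\bW'_n$ with $\cU_n\cup\cU_n^\perp\subset[\bW'_n]$. By Lemma \ref{Near}, the limit $Q$ of the regions $P_{\bW'_n}$ is non-empty. Every box in $\Phi(F)$ is supported by $[\bW']$, so $\Phi(F)$ is parallel into $Q$. By Lemma \ref{Basic}(1), $\Phi(F)\subset Q$ for every generic flat $F$.
\end{proof}

It remains to pass from asymptotic cones to bounded distances.

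\begin{lemma}\label{Divergence}
There is a constant $D_0=D_0(\lambda,\varepsilon,G,G')\geq1$ with the following property. Let $\phi:G\to G'$ be a $(\lambda,\varepsilon)$-quasi-isometry, and let $P\subset G$ and $P'\subset G'$ be maximal product regions. If $y\in P$ and $t=d(\phi(y),P')\geq D_0$, then there is $y'\in P$ such that
$$d(\phi(y),\phi(y'))\leq D_0t\quad\text{and}\quad d(\phi(y'),P')\geq2t.$$
\end{lemma}
\begin{proof}
Otherwise, take a counterexample $(\phi_n,P_n,P'_n,y_n,t_n)$ for $D_0=n$. Form the asymptotic cones with base points $y_n$ and $\phi_n(y_n)$ and scaling factors $t_n$. The limit map $\Phi$ sends $\lim P_n$ into a bounded neighborhood of $Q=\lim P'_n$, and it sends the base point $y$ to a point outside $Q$. Let $F$ be a generic flat through $y$. By Theorem \ref{FlatThm} and Lemma \ref{Basic}(1), $\Phi(F)\subset Q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
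Fix $o\in P$, and form the asymptotic cones with base points $o$ and $\phi(o)$ and scaling factors $n$. By Proposition \ref{ConeProduct}, there are maximal product regions $P'_n$ such that the limit map sends the limit of $P$ into $\lim P'_n$.

Let $y_0\in P$, so that $d(\phi(y_0),P'_n)<n$ for almost every $n$. We claim that $d(\phi(y_0),P'_n)<D_0$ for almost every $n$. If not, iterating Lemma \ref{Divergence} gives points $y_j\in P$ such that the numbers $r_j=d(\phi(y_j),P'_n)$ satisfy
$$2r_j\leq r_{j+1}\leq(D_0+1)r_j\quad\text{and}\quad d(\phi(y_0),\phi(y_j))\leq D_0r_j.$$
Let $z_n$ be the first of these points with $r_j\geq n$. Then $d(\phi(y_0),\phi(z_n))\leq D_0(D_0+1)n$. So $(z_n)$ defines a point in the limit of $P$ whose image is not in $\lim P'_n$. This contradiction proves the claim.

By the claim for $y_0=o$ and Lemma \ref{Maximal}(4), $P'_n$ is equal to a fixed region $P'$ for almost every $n$. Hence $\phi(P)$ lies in the $D_0$-neighborhood of $P'$. Similarly, a quasi-inverse of $\phi$ sends $P'$ into a neighborhood of a maximal product region $P''$, of radius depending only on $\lambda,\varepsilon,G,G'$. By Lemma \ref{Maximal}(3), $P''=P$. This bounds the Hausdorff distance between $\phi(P)$ and $P'$. Uniqueness also follows from Lemma \ref{Maximal}(3).
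\end{proof}

\begin{proof}[Proof of Corollary \ref{IntCor}]
(1) By Theorem \ref{MainThm} and Lemma \ref{Maximal}(4), the quasi-isometry induces a bijection of vertices and matches their stabilizers up to finite Hausdorff distance. An intersection of finitely many subgroups is at finite Hausdorff distance from the intersection of their $R$-neighborhoods, for every $R$ \cite[Lemma 2.2]{MSW11}. So the intersections of stabilizers are matched as well.

(2) This is the argument of \cite{KaL97}. Let $\mathcal P$ be the family of images of the maximal product regions in the target group $H$. By Theorem \ref{MainThm}, each left translation of $H$ sends each member of $\mathcal P$ to within a fixed Hausdorff distance $D$ of a unique member. This defines an action of $H$ on $\mathcal P$. For $Q\in\mathcal P$ and $x\in Q$, the member $x^{-1}\cdot Q$ passes within $D$ of the identity, so it takes finitely many values. Hence $Q$ lies in a bounded neighborhood of $\Stab(Q)$. Conversely, $\Stab(Q)x$ lies in the $D$-neighborhood of $Q$.
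\end{proof}

\subsection{Applications to Special Cube Complexes}\label{5.2}
The parallel copies of a convex subcomplex $C$ of a CAT(0) cube complex $X$ span a convex product $C\times C^\perp$. Suppose that $G$ acts geometrically on $X$. By \cite{HS20}, $X$ has a factor system if and only if each vertex lies in only finitely many subcomplexes of the form $\{c\}\times C^\perp$. In that case $G$ is an HHG. Its domains are the parallelism classes of these subcomplexes $F$, and its standard product regions are the subcomplexes $F\times F^\perp$ \cite{BHS17,HS20}.

\begin{proof}[Proof of Theorem \ref{CubeThm}]
First let $X$ be the universal cover of a compact weakly special cube complex $Y$. After passing to a finite cover, the hyperplanes of $Y$ are two-sided \cite[Section 5]{Hua17}, and an oriented edge is determined by its initial vertex and its oriented hyperplane. So a deck transformation sending one vertex of $\{c\}\times C^\perp$ to another matches the parallel copies of $C$ through these vertices. It therefore preserves $\{c\}\times C^\perp$. Hence $\{c\}\times C^\perp$ is a component of the preimage of one of the finitely many subcomplexes of $Y$, and $X$ has a factor system.

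In general, a product subcomplex $A\times B$ is contained in $F\times F^\perp$ for $F=B^\perp$. By Remark \ref{SameDef}, the maximal product subcomplexes and the maximal product regions therefore coincide up to uniformly bounded Hausdorff distance. Now apply Theorem \ref{MainThm}.
\end{proof}

For Theorem \ref{SubgroupThm} we need two more known results.

\begin{theorem}[{\cite[Theorem B and Section 4]{KKL98}}]\label{KKL}
Suppose that each of the groups $H_i$, $H'_j$ is not virtually cyclic and acts geometrically on a proper CAT(0) space with a rank one element. If $\Z^e\times H_1\times\cdots\times H_r$ and $\Z^{e'}\times H'_1\times\cdots\times H'_{r'}$ are quasi-isometric, then $e=e'$ and $r=r'$. Moreover, after reindexing, $H_i$ is quasi-isometric to $H_i'$ for each $i$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.12]{MO15}}]\label{MO}
Let $\Lambda$ be a finite graph which is not a join. A subgroup of the RAAG $A(\Lambda)$ which lies in no proper parabolic subgroup is virtually cyclic or acylindrically hyperbolic.
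\end{theorem}

Let $G=\pi_1(Y)$ for a compact special cube complex $Y$. Then $G$ is a subgroup of a RAAG $A(\Lambda)$, and the universal cover $X$ of $Y$ is a $G$-invariant convex subcomplex of the universal cover $X(\Lambda)$ of the Salvetti complex \cite{HW08}.

\begin{lemma}\label{Splitting}
With this notation, the following hold.
\begin{enumerate}
\item The stabilizer of a maximal product subcomplex has a finite index subgroup $\Z^e\times H_1\times\cdots\times H_r$ as in Theorem \ref{KKL}. Each $H_i$ is the fundamental group of a compact special cube complex of dimension less than $\dim Y$.
\item If $n+m\geq2$, then any subgroup $A\cong\F_2^n\times\Z^m$ of $G$ virtually stabilizes a maximal product subcomplex.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stabilizer acts cocompactly. By \cite{CS11}, a finite index subgroup $H$ acts cocompactly on a convex subcomplex $X_1\times\cdots\times X_k$, with $k\geq2$ and each $X_i$ essential and irreducible, and preserves this decomposition. After conjugating, we may assume that this subcomplex contains the identity of $A(\Lambda)$.

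Let $\Lambda_i$ be the set of edge labels in $X_i$. These sets are disjoint and pairwise joined in $\Lambda$, so the groups $H_i=H\cap A(\Lambda_i)$ generate their direct product. The group $H_i$ is the stabilizer of the copy of $X_i$ through the identity. It acts cocompactly on this copy, since $H$ permutes the pairwise disjoint copies. Thus $\prod_iH_i$ has finite index in $H$, and $X_i/H_i$ is compact special of smaller dimension. By rank rigidity \cite[Theorem A]{CS11}, $H_i$ contains a rank one isometry of $X_i$. The virtually cyclic $H_i$ are infinite cyclic, and together they form the factor $\Z^e$.

(2) After conjugating, the smallest parabolic subgroup containing $A$ is $A(\Lambda_0)$ for some $\Lambda_0\subset\Lambda$. By Theorem \ref{MO}, $\Lambda_0$ is a join of two subgraphs $\Lambda_1$ and $\Lambda_2$. The gate projection of $X$ to $X(\Lambda_0)=X(\Lambda_1)\times X(\Lambda_2)$ is convex and $A$-invariant. So it is a product, and both factors are unbounded because $A$ projects non-trivially to each $A(\Lambda_i)$.

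The gate projection of $X(\Lambda_0)$ to $X$ is parallel to it, and is thus an $A$-invariant product subcomplex of $X$. It lies in a bounded neighborhood of a maximal product subcomplex $P$. All the $A$-translates of $P$ then meet a fixed ball, so there are only finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SubgroupThm}]
Let $\Pi(G)$ be the set of pairs $(n,m)$ such that $G$ contains $\F_2^n\times\Z^m$. It does not change on passing to a finite index subgroup. So we may assume that $G=\pi_1(Y)$ and $G'=\pi_1(Y')$ with $Y,Y'$ compact special. We prove $\Pi(G)\subset\Pi(G')$ by induction on $\dim Y$.

Let $(n,m)\in\Pi(G)$. A subgroup of a RAAG contains $\Z$ if and only if it is infinite, and contains $\F_2$ if and only if it is non-amenable. So we may assume that $n+m\geq2$.

By Lemma \ref{Splitting}, $\F_2^n\times\Z^m$ embeds in a finite index subgroup $\Z^e\times H_1\times\cdots\times H_r$ of the stabilizer of a maximal product subcomplex. By Theorem \ref{CubeThm}, Lemma \ref{Splitting}(1) and Theorem \ref{KKL}, $G'$ contains a subgroup $\Z^e\times H'_1\times\cdots\times H'_r$ with $H'_i$ compact special and quasi-isometric to $H_i$. By induction, $\Pi(H_i)\subset\Pi(H'_i)$.

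Finitely many non-trivial normal subgroups of $\F_2$ have non-trivial intersection. So each of the $n$ free factors projects injectively to some $H_i$. Assign each factor to one such $i$, and let $n_i$ be the number of factors assigned to $i$. Their product projects injectively to $H_i$, because a normal subgroup of $\F_2^{n_i}$ which meets each factor trivially is central.

The image of $\Z^m$ in $H_i$ is free abelian, say of rank $m_i$. It commutes with the centerless group $\F_2^{n_i}\leq H_i$, so $(n_i,m_i)\in\Pi(H_i)\subset\Pi(H_i')$. Since $n=\sum_in_i$ and $m\leq e+\sum_im_i$, the group $\Z^e\times H'_1\times\cdots\times H'_r$ contains $\F_2^n\times\Z^m$.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[AGM25]{AGM25} C. Abbott, A. Genevois and E. Mart\'inez-Pedroza, \textit{Homotopy types of complexes of hyperplanes in quasi-median graphs and applications to right-angled Artin groups}, arXiv:2503.08411.

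\bibitem[AO25]{AO25} B. H. An and S. Oh, \textit{Quasi-isometry classification of certain graph 2-braid groups and its applications}, arXiv:2502.10366.

\bibitem[AO26]{AO26} B. H. An and S. Oh, \textit{Cubical structures and the large-scale geometry of graph braid groups}, arXiv:2602.15636.

\bibitem[BHS17]{BHS17} J. Behrstock, M. Hagen and A. Sisto, \textit{Hierarchically hyperbolic spaces I: curve complexes for cubical groups}, Geom. Topol. 21 (2017).

\bibitem[BHS19]{BHS19} J. Behrstock, M. Hagen and A. Sisto, \textit{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem[BHS21]{BHS21} J. Behrstock, M. Hagen and A. Sisto, \textit{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).

\bibitem[BKMM12]{BKMM12} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \textit{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

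\bibitem[BKS08]{BKS08} M. Bestvina, B. Kleiner and M. Sageev, \textit{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).

\bibitem[Bow16]{Bow16} B. Bowditch, \textit{Some properties of median metric spaces}, Groups Geom. Dyn. 10 (2016).

\bibitem[Bow18]{Bow18} B. Bowditch, \textit{Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. 293 (2018).

\bibitem[Bow24]{Bow24} B. Bowditch, \textit{Median algebras}, book manuscript, 2024.

\bibitem[CCMT15]{CCMT15} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \textit{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[CDEK25]{CDEK25} C. Cashen, P. Dani, A. Edletzberger and A. Karrer, \textit{RAAGedy right-angled Coxeter groups}, arXiv:2506.16789.

\bibitem[CS11]{CS11} P.-E. Caprace and M. Sageev, \textit{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

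\bibitem[CW04]{CW04} J. Crisp and B. Wiest, \textit{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. 4 (2004).

\bibitem[DHS20]{DHS20} M. Durham, M. Hagen and A. Sisto, \textit{Correction to the article Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. 24 (2020).

\bibitem[Fer12]{Fer12} P. Fernandes, \textit{Quasi-isometric properties of graph braid groups}, thesis, University of Oxford, 2012.

\bibitem[Gen26]{Gen26} A. Genevois, \textit{Polynomial hyperbolicity and products of free groups}, arXiv:2605.20419.

\bibitem[Ham05]{Ham05} U. Hamenst\"adt, \textit{Geometry of the mapping class groups III: quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem[HKS23]{HKS23} J. Huang, B. Kleiner and S. Stadler, \textit{Morse quasiflats II}, Adv. Math. (2023), arXiv:2003.08912.

\bibitem[HMS24]{HMS24} M. Hagen, A. Martin and A. Sisto, \textit{Extra-large type Artin groups are hierarchically hyperbolic}, Math. Ann. 388 (2024).

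\bibitem[HRSS22]{HRSS22} M. Hagen, J. Russell, A. Sisto and D. Spriano, \textit{Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms}, arXiv:2206.12244.

\bibitem[HS20]{HS20} M. Hagen and T. Susse, \textit{On hierarchical hyperbolicity of cubical groups}, Israel J. Math. 236 (2020).

\bibitem[Hua17]{Hua17} J. Huang, \textit{Top-dimensional quasiflats in CAT(0) cube complexes}, Geom. Topol. 21 (2017).

\bibitem[HW08]{HW08} F. Haglund and D. Wise, \textit{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[KaL97]{KaL97} M. Kapovich and B. Leeb, \textit{Quasi-isometries preserve the geometric decomposition of Haken manifolds}, Invent. Math. 128 (1997).

\bibitem[KKL98]{KKL98} M. Kapovich, B. Kleiner and B. Leeb, \textit{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).

\bibitem[KlL97]{KlL97} B. Kleiner and B. Leeb, \textit{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

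\bibitem[Mes03]{Mes03} R. Meshulam, \textit{Domination numbers and homology}, J. Combin. Theory Ser. A 102 (2003).

\bibitem[MO15]{MO15} A. Minasyan and D. Osin, \textit{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015).

\bibitem[MSW11]{MSW11} L. Mosher, M. Sageev and K. Whyte, \textit{Quasi-actions on trees II: finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. 214 (2011).

\bibitem[Oh22]{Oh22} S. Oh, \textit{Quasi-isometry invariants of weakly special square complexes}, Topology Appl. 307 (2022), 107945.

\bibitem[Oh26]{Oh26} S. Oh, \textit{Product subcomplexes and intersection complexes of weakly special square complexes}, arXiv:2609.25140.

\bibitem[PS23]{PS23} H. Petyt and D. Spriano, \textit{Unbounded domains in hierarchically hyperbolic groups}, Groups Geom. Dyn. 17 (2023).

\bibitem[She25]{She25} S. Shepherd, \textit{A cubulation with no factor system}, Algebr. Geom. Topol. 25 (2025).

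\end{thebibliography}
\end{document}
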